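\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\def\C{{\bf C}}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\U{{\bf U}}
\def\L{{\cal L}}
\def\M{{\cal M}}
\def\H{{\cal H}}
\def\A{{\cal A}}
\def\Fix{\mathop{\rm Fix}\nolimits}
\def\End{\mathop{\rm End}\nolimits}
\def\Tr{\mathop{\rm Tr}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\qed{$\Box$\vskip2mm}
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\begin{document}

\noindent{\Large\bf Rigidity of Hopf algebras and standard invariants\\ associated to vertex models}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip\noindent{\bf Abstract:} Banica described the standard invariant of a vertex model subfactor in terms of a Hopf algebra, the minimal model of a biunitary matrix. We prove that neither object has moduli, whatever the depth. In a connected analytic family of biunitaries almost all members have the same minimal model. Only countably many minimal models exist, and each is defined over a number field. For a given size, finitely many standard invariants have a given principal graph. The results on standard invariants hold for commuting squares with arbitrary connected inclusion graphs. We also describe the range of Banica's construction: it consists exactly of the compact matrix Kac algebras having an inner faithful matrix model over some compact space.

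\section*{Introduction}

Let $V=\C^m$ and $W=\C^n$. A unitary $u\in\L(V)\otimes\L(W)$ is a biunitary, of size $m\times n$, if its partial transpose $(t\otimes id)u$ is also unitary. It then defines a commuting square
$$\begin{matrix}\C\otimes\L(W)&\subset&\L(V)\otimes\L(W)\\ \cup&&\cup\\ \C&\subset&u(\L(V)\otimes\C)u^{-1}\end{matrix}\qquad(\Box_u)$$
and a subfactor of index $m^2$. In \cite{b} Banica attached to $u$ its minimal model $(H,v,\pi)$. This is the smallest Hopf algebra $H$ with a corepresentation $v$ and a representation $\pi$ such that $u=(id\otimes\pi)v$; it is now called the Hopf image \cite{bb}. His main theorem computes the standard invariant of the subfactor:
$$L(\Box_u)=L(v),$$
where $L(v)$ is the lattice of intertwiners of $v\otimes\hat v\otimes v\otimes\cdots$ for the minimal model of $u'=u_{12}((id\otimes t)u^{-1})_{13}$.

That theorem does not say which Hopf algebras and lattices occur, nor how they depend on $u$. Biunitaries come in continuous families. So do Kac algebras, by cocycle twisting. So do standard invariants of infinite depth with a fixed principal graph, for instance those of the diagonal subfactors given by $\Z^3$ and a $3$-cocycle. One could therefore expect $H$ and $L(\Box_u)$ to vary continuously with $u$. We prove that they never do. No assumption is made on the depth.

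\begin{itemize}
\item In a connected analytic family of biunitaries, almost all members have the same minimal model up to conjugation by $\U(m)$, and the other minimal models are quotients of it. There are countably many minimal models in all, and each is defined over a number field (Theorem \ref{hopf}).

\item The standard invariants of commuting squares with connected inclusion graphs have the same rigidity. For fixed inclusion data, finitely many of them have a given principal graph, and a lattice occurs as soon as each of its finite truncations occurs (Theorem \ref{squares}).

\item At most $3^{m^{4p}}$ lattices occur as the first $p$ levels of $L(\Box_u)$, for all $n$ together (Theorem \ref{trunc}).

\item The quantum group generated by a connected analytic family is already generated by $m+1$ generic members (Theorem \ref{gen}). Consequently the lattices $L(\Box_u)$ are exactly the lattices $L(v)$ of the compact matrix Kac algebras having an inner faithful model $H\to M_k(C(T))$, for some $k$ and some compact space $T$ (Theorem \ref{range} and Corollary \ref{cor}).
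\end{itemize}

The main observation is that a path of biunitaries can be conjugated, to first order, so that $(id\otimes\tr)(\dot uu^*)=(id\otimes\tr)(u^*\dot u)$. This one equation passes to all tensor products, and it prevents the intertwiners from moving.

\vskip2mm
{\em Comments.} At finite depth, the absence of deformations is Ocneanu rigidity (see \cite{eno}). The closest recent result is due to Bisch and Nicoara \cite{bn}. They prove that for fixed inclusion data and bounded depth there are finitely many commuting squares, all defined over one number field; see also \cite{hn}. At infinite depth the squares themselves can move and have transcendental entries, and our point is that their standard invariants stay rigid. Constancy for generic parameters had been found by direct computation in particular families, such as the deformed Fourier matrices \cite{bu,bb2} and Petrescu's matrices \cite{bn2}. The countability of the possible sequences of dimensions is elementary; what needs a proof is that these dimensions leave no room for further parameters. Brannan, Chirvasitu and Freslon \cite{bcf} passed from a matrix model to a finite dimensional representation for the quantum permutation groups $S_N^+$ with $N\le5$ or $N\ge10$, by an argument specific to them.

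The classical patterns for our statements are Malcev's local theorem on linear groups \cite{ma}, the theorem of Montgomery and Zippin on neighbouring subgroups \cite{mz}, and the generation of compact Lie groups by generic elements. The proof of Theorem \ref{trunc} uses Kato's parallel transport \cite{ka}. Our results concern standard invariants, not isomorphism classes of subfactors. Unitarity cannot be dropped from Theorems \ref{hopf} and \ref{gen}, as the last example shows.

\section{Deformations of biunitaries}

We write $\Tr$ for the matrix trace and $\tr$ for the normalised one. If $u=\sum e_{ij}\otimes u_{ij}$ has its coefficients in a $*$-algebra, put $\hat u=\sum e_{ij}\otimes u_{ij}^*$. Thus $u$ is biunitary when $u$ and $\hat u$ are unitary. The tensor product $u\otimes u'=u_{13}u'_{23}$ of two biunitaries is biunitary. For a word $w$ in two letters, let $u_w$ be the corresponding tensor product of copies of $u$ and $\hat u$, with underlying space $V_w$. Put
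$$\Fix(u_w)=\{\xi\in V_w\mid u_w(\xi\otimes1)=\xi\otimes1\},\qquad \End(u)=\{c\in\L(V)\mid[c\otimes1,u]=0\}.$$
An element $g\in\U(m)$ acts on $V_w$ by $g_w$, and $\Fix((gug^*)_w)=g_w\Fix(u_w)$. For a skew-adjoint $h$ we write $h_w$ for the derivative of $(e^{th})_w$ at $0$. Direct sums $u\oplus u'$ of biunitaries are taken in the second leg, with the same $V$.

\begin{defi}
A Kac pair $(H,v)$ consists of the Hopf $*$-algebra $H$ of a compact quantum group, with $S^2=id$, and of a unitary corepresentation $v\in\L(V)\otimes H$ whose coefficients generate $H$ as a $*$-algebra. Its conjugates are the pairs $(H,gvg^*)$ with $g\in\U(m)$.
\end{defi}

We use two known facts. First, by Woronowicz' duality \cite{w}, $H$ is the universal $*$-algebra generated by the coefficients of a biunitary $v$ subject to the relations $v_w(\xi\otimes1)=\xi\otimes1$, for all $w$ and all $\xi\in\Fix(v_w)$. In particular $(H,v)$ is a quotient of $(H',v')$ if and only if $\Fix(v'_w)\subset\Fix(v_w)$ for all $w$.

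Second, the minimal model $(H,v,\pi)$ of a biunitary $u$ is a Kac pair together with a $*$-representation $\pi$ whose kernel contains no nonzero Hopf ideal. It is a quotient of any other Kac pair through which $u$ factors (\cite{b}, Th.~1.1, Prop.~2.1, Th.~5.1). Moreover
\begin{equation}\label{fix}
\Fix(v_w)=\Fix(u_w).
\end{equation}
Indeed, for $\xi\in\Fix(u_w)$ the forms $f\in H^*$ with $(id\otimes f)(v_w)\xi=f(1)\xi$ make up a closed subalgebra. It contains the coefficients of $\pi$ and of $\pi S$, so it is $H^*$ by minimality. We also call the pair $(H,v)$ the minimal model of $u$.

\begin{prop}\label{gauge}
Let $u(t)$ be a $C^1$ path of biunitaries in $\L(V)\otimes\L(W)$.

(i) There is a skew-adjoint $h\in\L(V)$ such that, for every word $w$ and every $C^1$ path $\xi(t)\in\Fix(u(t)_w)$,
$$\dot\xi(0)-h_w\xi(0)\in\Fix(u(0)_w).$$

(ii) If $u(t)=u_0\oplus u_1(t)$, with $u_0$ constant and $\End(u_0)\subset\End(u_1(0))$, one can take $h=0$.
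\end{prop}

{\em Proof.} All expressions are evaluated at $t=0$. Put $E=id\otimes\tr$ and define the skew-adjoint operator
$$\kappa(u)=E(\dot uu^*)-E(u^*\dot u)\in\L(V).$$

{\em Step I.} The trace property and the unitarity of $\hat u$ give, for $k\in\L(W)$,
$$E(u(1\otimes k)u^*)=E(u^*(1\otimes k)u)=\tr(k)1.$$
For $y=u_{13}u'_{23}$ we have
$$\dot yy^*=(\dot uu^*)_{13}+u_{13}(\dot u'u'^*)_{23}u_{13}^*,\qquad y^*\dot y=u'^*_{23}(u^*\dot u)_{13}u'_{23}+(u'^*\dot u')_{23}.$$
Hence $\kappa(u\otimes u')=\kappa(u)\otimes1+1\otimes\kappa(u')$. By the trace property again, $\kappa(\hat u)$ is the entrywise complex conjugate of $\kappa(u)$. So $\kappa(u)=0$ implies $\kappa(u_w)=0$ for all $w$.

{\em Step II.} Assume $\kappa(u)=0$ and put $y=u_w$. Differentiating $y(\xi\otimes1)=\xi\otimes1$ gives
$$(y-1)(\dot\xi\otimes1)=-\dot y(\xi\otimes1).$$
Multiply by $(y-1)^*$ and apply $E$. Since $y^*$ fixes $\xi\otimes1$, we have $E(\dot y)\xi=E(\dot yy^*)\xi$, and so
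$$E\big((y-1)^*(y-1)\big)\dot\xi=\kappa(y)\xi=0.$$
As $\tr$ is faithful, $(y-1)(\dot\xi\otimes1)=0$. Thus (i) holds with $h=0$.

{\em Step III.} In general, replacing $u(t)$ by $e^{-th}u(t)e^{th}$ replaces $\kappa(u)$ by $\kappa(u)-\Lambda h$, where
$$\Lambda h=2h-E(u(h\otimes1)u^*)-E(u^*(h\otimes1)u).$$
The map $\Lambda$ commutes with $*$, and $\Tr(h^*\Lambda h)=(\Tr\otimes\tr)([h\otimes1,u]^*[h\otimes1,u])$. So $\Lambda$ is a positive operator on $\L(V)$, with kernel $\End(u)$. For $c\in\End(u)$ the trace property gives $\Tr(c\,\kappa(u))=0$. Hence there is a unique $h\perp\End(u)$ with $\Lambda h=\kappa(u)$, and it is skew-adjoint. Step II applied to $e^{-th}u(t)e^{th}$ and to $(e^{-th})_w\xi(t)$ proves (i).

{\em Step IV.} In the situation of (ii), apply Step III to $u_0^{\oplus N}\oplus u_1(t)$, whose fixed spaces do not depend on $N\ge1$. Let $n_0,n_1$ be the sizes of the second legs of $u_0,u_1$, and $\Lambda_0,\Lambda_1$ the corresponding operators. The equation becomes
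$$(Nn_0\Lambda_0+n_1\Lambda_1)h_N=n_1\kappa(u_1),\qquad h_N\perp\End(u_0)=\ker\Lambda_0.$$
Therefore $h_N\to0$. The conclusion of (i) holds for each $h_N$, hence for $h=0$. \qed

\section{Deformations of commuting squares}

By {\em inclusion data} we mean inclusions $B_0\subset B_1$ and $B_0\subset C_0\subset C_1$ of finite dimensional $C^*$-algebras, with connected graphs and compatible Markov traces $\tau$. Let $X$ be the set of trace preserving unital $*$-morphisms $\iota:B_1\to C_1$, equal to the identity on $B_0$, such that
$$\begin{matrix}C_0&\subset&C_1\\ \cup&&\cup\\ B_0&\subset&\iota(B_1)\end{matrix}$$
is a commuting square which is nondegenerate, that is, $C_1={\rm span}\,C_0\iota(B_1)$. Fix a Pimsner--Popa basis $y_1,\dots,y_d$ of $C_0$ over $B_0$. By the Markov property $\sum y_iy_i^*=\mu$ is a scalar. Let $\iota^*$ be the adjoint of $\iota$ for the scalar products given by $\tau$. For a commuting square, nondegeneracy is equivalent to
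\begin{equation}\label{basis}
c=\sum_iy_i\,\iota\iota^*(y_i^*c)
\end{equation}
for all $c\in C_1$. So $X$ is a real algebraic set.

We recall the standard facts (\cite{js}, Ch.~5). Let $(B_k)$ and $(C_k)$ be the Jones towers, with Jones projections $e_k\in B_{k+1}$ and $e_k\in C_{k+1}$ for $k\ge1$. The algebra $B_\infty=\bigcup B_k$ is generated by $B_1$ and the $e_k$. Each $\iota\in X$ extends to trace preserving maps $B_k\to C_k$ with $\iota(e_k)=e_k$, which depend polynomially on $\iota$. The resulting squares are again nondegenerate commuting squares. Hence $\iota^*(C_k)=B_k$ and (\ref{basis}) holds on every $C_k$. Put
$$Q_{ij}=B_i'\cap B_j,\quad Q_k=Q_{0k},\quad P_k(\iota)=\{x\in B_k\mid[\iota(x),C_0]=0\}\subset Q_k.$$
By Ocneanu's compactness theorem, the standard invariant of the subfactor obtained by iterating in the other direction is the lattice
$$L(\iota)=(P_{ij})_{0\le i\le j},\qquad P_{ij}=\iota^{-1}(C_i')\cap B_j=P_j(\iota)\cap Q_{ij},$$
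with its trace and its Jones projections. As in \cite{b}, one may take this as the definition. The {\em $p$-truncation} of the lattice is the part $j\le p$. It is determined by $P_p(\iota)$.

The group $G=\U(Q_1)$ acts on $B_\infty$: the automorphism $\theta_g$ is $ad(g)$ on $B_1$ and fixes the $e_k$. It preserves $\tau$ and each $Q_{ij}$. The group acts on $X$ by $g\iota=\iota\theta_g^{-1}$, and $P_k(g\iota)=\theta_gP_k(\iota)$. By differentiating and extending linearly we get, for each $h\in Q_1$, a derivation $\partial_h$ of $B_\infty$ which is $[h,\cdot\,]$ on $B_1$ and kills the $e_k$.

Let $q=(E_{B_0}(y_i^*y_j))\in M_d(B_0)$. This is a projection; put $D=qM_d(B_\infty)q$. For $\iota\in X$ define $\alpha:B_\infty\to D$ and $\Phi:D\to B_\infty$ by
$$\alpha(x)_{ij}=\iota^*(y_i^*\iota(x)y_j),\qquad\Phi(Y)=\mu^{-1}\iota^*\Big(\sum_{i,j}y_i\iota(Y_{ij})y_j^*\Big).$$
For $x\in Q_k$ put $\beta(x)=(q_{ij}x)$ and $Tx=\Phi\beta(x)=\mu^{-1}\iota^*(\sum y_i\iota(x)y_i^*)$. Neither $D$ nor the $*$-morphism $\beta$ depends on $\iota$.

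\begin{lemm}\label{transfer}
(i) $\alpha$ is a unital $*$-morphism. The map $\Phi$ is unital, completely positive and faithful, and $\Phi(\alpha(a)Y\alpha(b))=a\Phi(Y)b$.

(ii) $T$ preserves each $Q_{ij}$, and $P_k=\{x\in Q_k\mid\alpha(x)=\beta(x)\}=\{x\in Q_k\mid Tx=x\}$.

(iii) $Q_k=P_k\oplus(1-T)Q_k$. The corresponding projection onto $P_k$ is a $*$-preserving $P_k$-bimodule map, and it preserves each $Q_{ij}$ with $j\le k$.
\end{lemm}

{\em Proof.} (i) By (\ref{basis}) we have $\iota(x)y_j=\sum_iy_i\iota(\alpha(x)_{ij})$. This gives the multiplicativity of $\alpha$, the bimodule property and $\Phi(q)=1$. Faithfulness follows from $\tau\Phi(Y)=\mu^{-1}\sum\tau(Y_{ii})$.

(ii) If $x\in Q_{ij}$ then $\beta(x)$ commutes with $\alpha(B_i)\subset M_d(B_i)$, so $Tx\in Q_{ij}$. The formula in the proof of (i) shows that $\alpha(x)=\beta(x)$ if and only if $\iota(x)$ commutes with the $y_j$. This is the first equality, and it gives $Tx=x$ on $P_k$.

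For the converse we construct a faithful $T$-invariant functional. On $Q_0=Z(B_0)$ the map $T$ is a stochastic matrix. It is irreducible, because for minimal central projections $z_1,z_2$ we have $\tau(z_1Tz_2)>0$ exactly when $z_1C_0z_2\ne0$, and $B_0\subset C_0$ is connected. So there is a positive invertible $z\in Z(B_0)$ with $\tau(zTx)=\tau(zx)$ for $x\in Q_0$. The same holds for $x\in Q_k$. Indeed $\tau(zTx)=\mu^{-1}\sum\tau(y_i^*zy_i\iota(x))$, so by the commuting square condition both sides depend only on $E_{B_0}(x)\in Q_0$. Now if $Tx=x$ then
$$\Phi\big((\beta(x)-\alpha(x))^*(\beta(x)-\alpha(x))\big)=T(x^*x)-x^*x.$$
This positive element is killed by $\tau(z\,\cdot)$, so it is zero. Hence $\alpha(x)=\beta(x)$.

(iii) $T$ is a contraction of $Q_k$, so we have the direct sum, and the projection is the limit of the Ces\`aro means of the powers of $T$. By (i) and (ii), $T$ itself has the stated properties. \qed

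\begin{prop}\label{gauge2}
Let $\iota(t)$ be a $C^1$ path in $X$. There is a skew-adjoint $h\in Q_1$ such that, for every $k$ and every $C^1$ path $x(t)\in P_k(\iota(t))$,
$$\dot x(0)-\partial_hx(0)\in P_k(\iota(0)).$$
\end{prop}

{\em Proof.} We work at $t=0$. For $h\in Q_1$ let $\tilde\partial_h$ be the derivation of $D$ obtained by applying $\partial_h$ to each entry. Then $\Phi\tilde\partial_h\alpha$ is a derivation of $B_\infty$. It kills the $e_k$, since $\alpha(e_k)=\beta(e_k)$. On $B_1$ it is $x\mapsto\Phi([\beta(h),\alpha(x)])=[Th,x]$. So it equals $\partial_{Th}$. For $x\in P_k$ we have $\tilde\partial_h\alpha(x)=\tilde\partial_h\beta(x)=\beta(\partial_hx)$, and therefore
\begin{equation}\label{comm}
T\partial_hx=\partial_{Th}x.
\end{equation}

Likewise $\Phi\dot\alpha$ is a $*$-derivation of $B_\infty$ which preserves $B_1$. It kills $B_0$ and the $e_k$, because on these elements $\alpha$ does not depend on $\iota$. Derivations of $B_1$ are inner, so $\Phi\dot\alpha=\partial_c$ for some skew-adjoint $c\in Q_1$. By Lemma \ref{transfer} we can write $c=c_0+(T-1)h$, with $Tc_0=c_0$ and $h$ skew-adjoint.

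Differentiate $\alpha(x)=\beta(x)$ and apply $\Phi$. This gives $\partial_cx=(T-1)\dot x$. By (\ref{comm}),
$$(T-1)(\dot x-\partial_hx)=\partial_{c_0}x.$$
By (\ref{comm}) again the right side is fixed by $T$. Since $P_k\cap(1-T)Q_k=0$, both sides vanish. \qed

Proposition \ref{gauge2} controls the position of $P_k$ inside $Q_k$. If only the isomorphism class of the lattice is wanted, the algebras $C_0$ and $C_1$ need not be fixed.

\begin{theo}\label{trunc}
Fix $B_0\subset B_1$ and $p\ge1$. The lattices $L(\iota)$, for all possible $C_0$, $C_1$ and $\iota$, have at most $3^{(\dim Q_p)^2}$ $p$-truncations up to isomorphism. The lattices $L(v)$ of all Kac pairs with $\dim V=m$ have at most $3^{m^{4p}}$ $p$-truncations.
\end{theo}

{\em Proof.} Let ${\cal F}$ be the set of $*$-preserving linear maps $F:Q_p\to Q_p$ which fix $1,e_1,\dots,e_{p-1}$, preserve the $Q_{ij}$ with $j\le p$, and satisfy
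$$F^2=F,\qquad F(F(x)y)=F(x)F(y)=F(xF(y)).$$
The range of $F$ is a $*$-subalgebra, and its intersections with the $Q_{ij}$ form a truncated lattice. By Lemma \ref{transfer}, the $p$-truncation of each $L(\iota)$ arises in this way.

For a Kac pair take $B_k=\L(V\otimes V^*\otimes\cdots)$, with $k$ terms, and $F(x)=(id\otimes\int)(y(x\otimes1)y^*)$. Here $y=v\otimes\hat v\otimes\cdots$ has $p$ terms and $\int$ is the Haar state. This is the conditional expectation onto $\End(y)$. It preserves the $Q_{ij}$: the last $p-j$ legs of $y$ cancel by unitarity, and the first $i$ legs cancel as in Step I of Proposition \ref{gauge}, because $\int$ is a trace. Here $\dim Q_p=m^{2p}$.

The set ${\cal F}$ is defined by equations of degree at most $2$ in $N=(\dim Q_p)^2$ real variables. By Milnor's bound \cite{mi} it has at most $2\cdot3^{N-1}$ connected components. Two points of one component are joined by a semialgebraic path, which can be reparametrised to be piecewise $C^1$. So it suffices to show that the truncated lattice is constant along a $C^1$ path $F(t)$.

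Let $U(t)$ be the solution of $\dot U=[\dot F,F]U$ with $U(0)=1$. It is invertible, it preserves each $Q_{ij}$, and $U(t)F(0)=F(t)U(t)$ (\cite{ka}, II.4.2). For $x$ in the range of $F(0)$, the path $x(t)=U(t)x$ satisfies
$$F(t)x(t)=x(t),\qquad F(t)\dot x(t)=0.$$
These conditions imply $\dot x=\dot Fx$, so they determine the path from its initial value. If $x(t)$ and $y(t)$ satisfy them, so do $x(t)^*$ and $x(t)y(t)$, because
$$F(\dot xy+x\dot y)=F(\dot x)y+xF(\dot y)=0.$$
So do the constant paths $1$ and $e_k$. Thus $U(t)$ is a $*$-isomorphism between the ranges, which respects the lattices and the Jones projections. It preserves $\tau$, since $\tau$ is constant along any continuous path of projections in $B_p$. \qed

\section{Rigidity of minimal models and of standard invariants}

We treat two situations at once.

(a) $X$ is the set of $m\times n$ biunitaries, $G=\U(m)$, $\H_p=\bigoplus_{|w|\le p}V_w$ and $I_p(u)=\bigoplus_{|w|\le p}\Fix(u_w)$.

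(b) $X$ and $G$ are as in the second section, $\H_p=Q_p$ and $I_p(\iota)=P_p(\iota)$.

In both cases $X$ is a real algebraic set, whose points we denote by $u$. The compact group $G$ acts on $X$, and acts unitarily on $\H_1\subset\H_2\subset\cdots$. The space $I_p(u)$ is the kernel of a matrix $A_p(u)$ which is polynomial in the real coordinates of $u$. We have $I_p(u)=I_{p+1}(u)\cap\H_p$ and $I_p(gu)=gI_p(u)$. All these data are defined over one number field $K_0$, stable under complex conjugation. In case (b) this is because the weights of the Markov traces are algebraic, and $B_{k+1}=B_k\otimes_{B_{k-1}}B_k$. We write $I(u)$ for the sequence $(I_p(u))$, and we call two subspaces, or two sequences, conjugate if they lie in the same $G$-orbit.

A {\em family} is a real analytic map $s\mapsto u(s)$ from a connected real analytic manifold $\M$ to $X$. A property holds for {\em very general} $s$ if it holds outside a countable union of proper closed analytic subsets. The exceptional set is then meagre and has measure zero, and it is countable if $\dim\M=1$. We will use the fact that every semialgebraic set is a finite disjoint union of connected analytic submanifolds (\cite{bcr}, Prop.~2.9.10), which we call strata.

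\begin{prop}\label{family}
Let $u(s)$ be a family and let $\M_p$ be the set where $\dim I_p(u(s))$ is minimal. The spaces $I_p(u(s))$ with $s\in\M_p$ are all conjugate. Moreover there is a sequence $I$ such that every $I(u(s))$ contains a conjugate of $I$, with equality for $s\in\bigcap_p\M_p$, hence for very general $s$.
\end{prop}

{\em Proof.} Let $d_p$ be the minimal dimension. Write the characteristic polynomial of $A_p^*A_p$ as $z^{d_p}\chi(z)$. The coefficients of $\chi$ are analytic on $\M$, and $\M_p=\{\chi(0)\ne0\}$. On $\M_p$ the orthogonal projection onto $I_p$ is $\Pi=\chi(A_p^*A_p)/\chi(0)$.

Consider a $C^1$ path in $\M_p$. Apply Proposition \ref{gauge} or \ref{gauge2} to the paths $\Pi(t)\xi$, with $\xi\in I_p$. We get an element $h$ of the Lie algebra of $G$ such that $(1-\Pi)\dot\Pi\Pi=(1-\Pi)h\Pi$. As $h$ is skew-adjoint, this means that $\dot\Pi=[h,\Pi]$. Hence for any $G$-invariant real polynomial $f$ on $\L(\H_p)$, the function $f(\Pi)$ is locally constant on $\M_p$. Let $c$ be one of its values. Then $\chi(0)^{\deg f}(f(\Pi)-c)$ extends analytically to $\M$ and vanishes on an open set, so it vanishes everywhere. The invariant polynomials separate the orbits of a compact group, and the first assertion follows.

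By Baire's theorem we can choose $s_0\in\bigcap\M_p$. Put $I=I(u(s_0))$. Since $\M_p$ is dense and $G$ is compact, for any $s$ the set $\{g\in G\mid gI_p\subset I_p(u(s))\}$ is not empty. These compact sets decrease with $p$, so they have a common point. For $s\in\bigcap\M_p$ the inclusions are equalities by dimension. \qed

\begin{theo}\label{abstract}
(i) For each $p$ the spaces $I_p(u)$, $u\in X$, fall into finitely many conjugacy classes.

(ii) The sequences $I(u)$ fall into countably many conjugacy classes. Only finitely many of these have a given sequence of dimensions.

(iii) Let $J=(J_p)$ satisfy $J_p=J_{p+1}\cap\H_p$, and assume that each $J_p$ is conjugate to some $I_p(u_p)$. Then $J=I(u)$ for some $u\in X$. Moreover there is $p_0$ such that $I(u')$ contains a conjugate of $J$ whenever $I_{p_0}(u')$ is conjugate to $J_{p_0}$.

(iv) For each $u$ there are $g\in G$ and a number field $K$ such that all the spaces $gI_p(u)$ are defined over $K$.
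\end{theo}

{\em Proof.} (i) Decompose the level sets of $\dim I_p$ into strata and apply Proposition \ref{family} to each stratum.

(ii) For a sequence of integers $d=(d_p)$ consider the algebraic set
$$Z_d=\{u\in X\mid\dim I_p(u)\ge d_p\mbox{ for all }p\}.$$
By Hilbert's basis theorem it is already defined by the conditions with $p\le p_1$, for some $p_1$. So only countably many sets $Z_d$ exist. Fix a decomposition of each of them into strata. If $\dim I_p(u)=d_p$ for all $p$, then $u$ realises all the minimal dimensions on its stratum of $Z_d$. By Proposition \ref{family} the class of $I(u)$ depends only on that stratum.

(iii) Put $d_p=\dim J_p$ and call $u$ $p$-good if $I_p(u)$ is conjugate to $J_p$. The sets of $p$-good points are nonempty and decreasing, and they lie in $Z_d$ for $p\ge p_1$. Choose $p_0\ge p_1$ so large that every stratum of $Z_d$ containing a $p_0$-good point contains $p$-good points for all $p$. On such a stratum the minimal dimension of $I_p$ is $d_p$, and the class attached to it by Proposition \ref{family} is that of $J_p$. By compactness of $G$ the sequence $I$ of that proposition is conjugate to $J$. Both assertions follow.

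(iv) Identify subspaces with orthogonal projections, and let ${\bf A}$ be the field of real algebraic numbers. The relation ``$I_p(u)$ and $I_p(u')$ are conjugate'' is semialgebraic over ${\bf A}$, and by (i) it has finitely many classes. By the Tarski--Seidenberg transfer principle each class contains a point with coordinates in ${\bf A}$. So the orbit $O_p$ of $I_p(u)$ is semialgebraic over ${\bf A}$ and has an algebraic point.

The stabilisers of the $I_p(u)$ form a decreasing sequence of closed subgroups of the compact Lie group $G$. So they are constant from some $p_2$ on. Replace $u$ by a conjugate for which $I_{p_2}(u)$ is algebraic. For $p\ge p_2$ the space $I_p(u)$ is then the only point of $O_p$ whose intersection with $\H_{p_2}$ is $I_{p_2}(u)$. A one-point set which is semialgebraic over ${\bf A}$ has algebraic coordinates, so all the $I_p(u)$ are algebraic.

On the other hand, the projection onto $I_p(u)=\ker A_p(u)$ has its entries in the field $K_1$ generated over $K_0$ by $\sqrt{-1}$ and the real coordinates of $u$. This field does not depend on $p$, and it is finitely generated. So $K=K_1\cap\overline{\bf Q}$ is a number field, and it contains all these entries. \qed

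We now translate these results. In case (a), by (\ref{fix}) and Woronowicz' duality, $I(u)$ gives the defining relations of the minimal model, and inclusions between such sequences correspond to quotient maps. So Proposition \ref{family} and Theorem \ref{abstract} give the following.

\begin{theo}\label{hopf}
(i) For any family $u(s)$ of biunitaries there is a Kac pair $(H,v)$ such that the minimal model of every $u(s)$ is a quotient of a conjugate of $(H,v)$. For very general $s$ it is a conjugate of $(H,v)$.

(ii) Up to conjugation, biunitaries have only countably many minimal models. For a given size, finitely many of them have given dimensions $\dim\Fix(v_w)$.

(iii) Every minimal model has a conjugate whose defining relations have their coefficients in a number field.

(iv) Let $(H,v)$ be a Kac pair. Assume that for each $p$ there is an $m\times n$ biunitary $u$ with $\Fix(u_w)=\Fix(v_w)$ for $|w|\le p$. Then $(H,v)$ is the minimal model of an $m\times n$ biunitary. \qed
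\end{theo}

\begin{theo}\label{squares}
(i) For any family $\iota(s)$ of commuting squares there is a lattice $L$ which embeds in every $L(\iota(s))$, and which is isomorphic to $L(\iota(s))$ for very general $s$.

(ii) Up to isomorphism there are only countably many lattices $L(\iota)$. For given inclusion data, finitely many of them have a given principal graph.

(iii) Every $L(\iota)$ is defined over a number field, together with its trace and its Jones projections.

(iv) Fix the inclusion data, and let $L$ be a standard invariant. If each truncation of $L$ is isomorphic to that of some $L(\iota)$, then $L$ is isomorphic to some $L(\iota)$.
\end{theo}

{\em Proof.} Conjugate sequences give isomorphic lattices. The rooted principal graph determines the dimensions of the $P_p$, and there are countably many inclusion data. So (i), (ii) and (iii) follow from case (b) above.

For (iv), consider for each $p$ the classes of those $P_p(\iota)$ which give the $p$-truncation of $L$. By Theorem \ref{abstract} (i) they form a finite nonempty set. By K\"onig's lemma we can choose a compatible sequence of classes, and then compatible representatives $J_p$. Theorem \ref{abstract} (iii) gives one $\iota$ such that $L(\iota)$ and $L$ have isomorphic $p$-truncations for all $p$. The sets of these isomorphisms are compact and nonempty, so their projective limit is not empty. \qed

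{\em Example.} The squares $\Box_u$ correspond to $B_0=\C$, $B_1=\L(V)$, $C_0=\L(W)$ and $C_1=\L(V\otimes W)$. The spin models correspond to $B_0=\C$, $B_1=C_0=\C^N$ and $C_1=M_N(\C)$. So the complex Hadamard matrices of order $N$ give finitely many standard invariants for each principal graph. An analytic one-parameter family of such matrices gives a single standard invariant outside a countable set of parameters.

\section{Generating families and matrix models}

We return to biunitaries. The quantum group generated by a family $u(s)$ is the Kac pair whose fixed spaces are $\bigcap_s\Fix(u(s)_w)$. Each of these intersections is reached by finitely many members, but the number needed could a priori grow with $w$. We show that it does not.

\begin{lemm}\label{commutant}
For any family $u(s)$ of $m\times n$ biunitaries there are $s_1,\dots,s_m$ such that $\bigcap_i\End(u(s_i))=\bigcap_s\End(u(s))$.
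\end{lemm}

{\em Proof.} A set of members generates a unital $*$-subalgebra of $\L(V)$, through the elements $(id\otimes f)u(s)$ with $f\in\L(W)^*$. Its commutant is the intersection of the corresponding $\End(u(s))$. Let $\A$ be the algebra generated by the whole family.

We first show that an irreducible $\A$-submodule $S$ of dimension $d$ stays irreducible for some $d$ members. Let ${\cal B}\subset\L(S)$ be generated by the members chosen so far, and let $e<d$ be the largest dimension of an irreducible ${\cal B}$-submodule.

If ${\cal B}$ is not a factor, let $S_0\ne S$ be the isotypic component of such a submodule. Add a member which does not preserve $S_0$. Then $e$ increases. Indeed, otherwise each irreducible submodule for the new algebra would be contained in $S_0$ or orthogonal to it, and $S_0$ would be invariant.

If ${\cal B}$ is a factor, the irreducible submodules for any larger algebra have dimensions divisible by $e$. Add a member which enlarges ${\cal B}$. If $e$ does not increase, the new algebra is not a factor, and by the previous case one more member makes $e$ increase. So at most two members take us from $e$ to at least $2e$.

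Thus two members suffice to reach $e\ge2$, and from then on $e$ gains on average at least one per member. So $d$ members suffice.

Now decompose $V$ into irreducible $\A$-modules and let $S,S'$ be two summands, possibly equal. The points of $\M^m$ having more intertwiners $S\to S'$ than $\A$ has form a closed analytic subset. It is enough to prove that this subset is proper, since $\M^m$ is connected and there are finitely many pairs. If $S\simeq S'$ this was just done. Otherwise choose $d=\max(\dim S,\dim S')$ members which are irreducible on both; the generic choice will do. If they have a nonzero intertwiner, it is unique up to a scalar and $2d\le m$. One more member removes it, and $d+1\le m$. \qed

\begin{theo}\label{gen}
Let $u(s)$ be a family of $m\times n$ biunitaries. For very general $(s_0,\dots,s_m)\in\M^{m+1}$, the biunitary $u=u(s_0)\oplus\dots\oplus u(s_m)$ satisfies
$$\Fix(u_w)=\bigcap_{s\in\M}\Fix(u(s)_w)\qquad\mbox{for all }w.$$
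That is, its minimal model is the quantum group generated by the whole family.
\end{theo}

{\em Proof.} For a fixed $w$ the equality fails on a closed analytic subset of $\M^{m+1}$, so it is enough to find one point where it holds. Take $s_1,\dots,s_m$ as in Lemma \ref{commutant}, and put
$$u_0=u(s_1)\oplus\dots\oplus u(s_m),\qquad J(s)=\Fix((u_0\oplus u(s))_w).$$
Choose an open ball in $\M$ on which $\dim J(s)$ is minimal. The projection onto $J(s)$ is smooth there, and its derivative vanishes by Proposition \ref{gauge} (ii). So $J(s)$ is a constant subspace $J$ on the ball. A vector of $J$ is fixed by $u(s)_w$ for all $s$ in the ball, hence for all $s\in\M$ by analyticity. \qed

{\em Example.} The bound $m+1$ does not depend on $n$ or on $\dim\M$, and it exceeds the best possible bound by at most one. Indeed, take $n=1$ and the family of reflections of $\R^m$. Fewer than $m$ of them have a common nonzero fixed vector, while the whole family has none.

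For $m=2$ and $m=4$ the bound is attained. In these dimensions there are $m+1$ anticommuting self-adjoint unitaries $\gamma_i$ on $\C^m$. Put $\gamma(s)=\sum s_i\gamma_i$ for $s$ in the unit sphere of $\R^{m+1}$. Given $s_1,\dots,s_m$, choose a unit vector $s$ orthogonal to them. Then $\gamma(s)^{\otimes2}$ commutes with each $\gamma(s_i)^{\otimes2}$, but not with all the $\gamma(s')^{\otimes2}$. We have not determined the best bound for the other $m\ge3$.

\vskip2mm
Recall that a set of representations of $H$ is inner faithful if their common kernel contains no nonzero Hopf ideal.

\begin{theo}\label{range}
For a Kac pair $(H,v)$ the following conditions are equivalent:

(i) $(H,v)$ is the minimal model of a biunitary.

(ii) There is an inner faithful $*$-morphism $H\to M_k(C(T))$, for some integer $k$ and some compact space $T$.

(iii) For some $k$, the set of $*$-representations of $H$ of dimension at most $k$ is inner faithful.
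\end{theo}

{\em Proof.} For (i) $\Rightarrow$ (ii) take for $T$ a point. For (ii) $\Rightarrow$ (iii) evaluate at the points of $T$.

Assume (iii). For each $j\le k$, the map $\rho\mapsto(id\otimes\rho)v$ identifies the $*$-representations on $\C^j$ with a real algebraic set of $m\times j$ biunitaries. Decompose these sets into strata, and choose $m+1$ representations in each stratum as in Theorem \ref{gen}. Their direct sum $\pi$ is finite dimensional, and $u=(id\otimes\pi)v$ satisfies
$$\Fix(u_w)\subset\Fix((id\otimes\rho)v_w)$$
for every word $w$ and every $\rho$ of dimension at most $k$. Let $(H',v')$ be the minimal model of $u$, which is a quotient of $(H,v)$. By (\ref{fix}), each such $\rho$ satisfies the defining relations of $H'$, so it factors through $H'$. The kernel of $H\to H'$ is thus a Hopf ideal killed by all these $\rho$. By (iii) it is zero. \qed

\begin{coro}\label{cor}
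A lattice is of the form $L(\Box_u)$, with $u$ a biunitary, if and only if it is of the form $L(v)$ for a Kac pair satisfying the conditions of Theorem \ref{range}.
\end{coro}

{\em Proof.} One direction is Banica's theorem (\cite{b}, Th.~4.1). Conversely, let $\pi$ be a finite dimensional inner faithful $*$-representation of $H$ and put $u=(id\otimes(\pi\oplus\varepsilon))v$. Then $u'=(id\otimes\rho)v$, where $\rho$ is the tensor product of $\pi\oplus\varepsilon$ with its dual. As $\rho$ contains $\pi$, the minimal model of $u'$ is $(H,v)$. So $L(\Box_u)=L(v)$. \qed

{\em Example.} The minimal model is defined in \cite{b} for every invertible solution of $(t\otimes id)u^{-1}=((t\otimes id)u)^{-1}$. Theorems \ref{hopf} and \ref{gen} fail in that generality.

Let $\lambda\in\C^*$ not be a root of unity. Let $H_\lambda=\C[x]\rtimes\Z$ be generated by a primitive element $x$ and a group-like element $g$, with $gxg^{-1}=\lambda x$. It is cocommutative, so $S^2=id$. Put
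$$v=\begin{pmatrix}1&x&0\\0&1&0\\0&0&g\end{pmatrix},\qquad\pi(x)=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad\pi(g)=\begin{pmatrix}\lambda&0\\0&1\end{pmatrix}.$$
Then $u(\lambda)=(id\otimes\pi)v$ is a solution of size $3\times2$. In its minimal model $g$ has infinite order and $x\ne0$. By the Cartier--Kostant structure theorem for cocommutative Hopf algebras, this minimal model is $H_\lambda$ itself. The Hopf algebra $H_\lambda$ determines $\lambda^{\pm1}$, so we get uncountably many minimal models.

If $\lambda_1,\dots,\lambda_k$ are distinct, the minimal model of $u(\lambda_1)\oplus\dots\oplus u(\lambda_k)$ is in the same way $\C[x_1,\dots,x_k]\rtimes\Z$, with $gx_ig^{-1}=\lambda_ix_i$ and $x=\sum x_i$. It grows strictly with $k$, so no finite set of members generates the same Hopf algebra as the whole family.

\end{document}
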